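\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\hb{\hfill$\square$}

\title{Closed Reeb orbits in the presence of a continuous symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We show that a smooth compact star-shaped hypersurface in $\R^{2n}$ which is invariant under a circle of linear symplectic maps carries at least $n$ closed characteristics. No convexity, index or non-degeneracy condition is imposed. Thus the multiplicity conjecture holds for hypersurfaces with a continuous linear symmetry. The same bound holds for circle invariant contact forms on all closed $(2n-1)$-manifolds whose contact distribution is equivariantly stably polarized. If the closed orbits are finite in number, one of them is irrationally elliptic.}
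\end{abstract}

\section{Introduction and main results}

We study the number of closed Reeb orbits of contact forms with a circle symmetry. Let $Y$ be a closed connected manifold of dimension $2n-1\ge3$, and let $\alpha$ be a $C^\infty$ contact form on $Y$, with Reeb field $R$ and contact distribution $\xi=\ker\alpha$. Closed orbits are counted as subsets of $Y$, and $A_y$ denotes the minimal period of a closed orbit $y$. We call $y$ {\it irrationally elliptic} if all eigenvalues of its linearized return map lie on the unit circle and none is a root of unity.

\medskip
{\bf Definition 1.1.} {\it A {\rm circle symmetry} of $(Y,\alpha)$ is a non-trivial smooth action $\rho$ of $S^1=\R/\Z$ preserving $\alpha$. Its generator is denoted by $X$, and $\mu=\alpha(X)$ is its {\rm momentum}. We say that $\xi$ is {\rm equivariantly stably polarized} if

{\rm (P)} for some unitary representation $U$ of $S^1$, the symplectic vector bundle $\xi\oplus U$ has an invariant Lagrangian subbundle.}

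\medskip
The {\it multiplicity conjecture} asserts that every compact star-shaped hypersurface in $\R^{2n}$ carries at least $n$ closed characteristics, as many as an irrational ellipsoid (cf. \cite{Eke}, p.~198, and \cite{CGG}). For $n\ge3$ and without further hypotheses, even the existence of a second closed characteristic is open. Our main result is the following.

\medskip
{\bf Theorem 1.2.} {\it If $(Y^{2n-1},\alpha)$ has a circle symmetry satisfying {\rm (P)}, then it has at least $n$ closed Reeb orbits.}

\medskip
{\bf Corollary 1.3.} {\it Let $\Sigma\subset\R^{2n}$ be a smooth compact connected hypersurface of contact type, for instance a star-shaped one. If $\Sigma$ is invariant under a circle subgroup of ${\rm Sp}(2n)$, then it carries at least $n$ closed characteristics.}

\medskip
Irrational ellipsoids show that the bound is sharp. Condition (P) also holds for Brieskorn manifolds with their weighted circle actions, and for invariant hypersurfaces of contact type in cotangent bundles with lifted circle actions. The next theorem, on stability, does not require (P).

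\medskip
{\bf Theorem 1.4.} {\it Suppose that $(Y,\alpha)$ has a circle symmetry and finitely many closed Reeb orbits. Then every point at which $\mu$ has a non-zero local extremum lies on an irrationally elliptic closed orbit, which is a non-degenerate critical circle of $\mu$. In particular there is an irrationally elliptic closed orbit, and there are two if neither $\max\mu$ nor $\min\mu$ is zero.}

\medskip
{\bf Remark 1.5.} One closed characteristic was found by P. Rabinowitz \cite{Rab} on star-shaped hypersurfaces, and by C. Viterbo \cite{Vit} on those of contact type. In dimension three, D. Cristofaro-Gardiner and M. Hutchings \cite{CrH} obtained two closed orbits for every contact form. In \cite{LoZ}, Y. Long and C. Zhu obtained $[n/2]+1$ closed characteristics on convex hypersurfaces, and $n$ on non-degenerate convex ones. In \cite{CGG}, E. \c Cineli, V. Ginzburg and B. G\"urel proved the conjecture for all dynamically convex hypersurfaces. For non-degenerate flows weaker index conditions suffice, cf. \cite{GGM}. Finite symmetry groups were combined with convexity assumptions in \cite{LLZ} and \cite{ALM}.

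The closest earlier results concern circle actions. In \cite{BaR}, A. Banyaga and P. Rukimbira showed that a circle symmetry yields two closed orbits. The bound $n$ was proved by P. Rukimbira \cite{Ruk} for $K$-contact forms. It was proved by F. Josellis and W. Klingenberg \cite{JoK} for hypersurfaces of contact type in $\C^n\setminus\{0\}$ which have $H^1=0$ and are invariant under the Hopf action. In these results the closed orbits are critical circles of a function on $Y$. That method cannot give Corollary 1.3: if the circle rotates a single coordinate of $\C^n$, then $\mu$ may have just one critical circle outside the fixed sphere $S^{2n-3}$, and on this sphere the symmetry imposes no condition.

We use (P) only to reduce the problem to finite dimensions, in Lemma 5.2, and we do not know whether it can be dropped. The conjecture without symmetry is not addressed here.

\medskip
The proofs have two main ingredients. Suppose that there are finitely many closed orbits, and let $x$ be one on which $\mu$ is maximal. First, we show that $x$ is a non-degenerate maximum (Theorem 4.1). This plays the role of the theorems on symplectically degenerate maxima in \cite{Hin} and \cite{GHHM}, but it allows elliptic and degenerate directions to occur together. Second, at a common period of $e$ of the $n-1$ normal frequencies of $x$, a Morse index attached to $x$ jumps by $2e$. The local effect of such a jump is the subject of \cite{Wei}, \cite{Mos} and \cite{FaR}. We show by torus equivariant Morse theory that globally it forces $e$ further closed orbits (Proposition 5.1).

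On $\C^N$ we write $J=\sqrt{-1}$, $\omega=\langle J\cdot,\cdot\rangle$ and $X_H=J\nabla H$, so that $\iota_{X_H}\omega=-dH$. Periods need not be minimal, and a constant solution has every period. Cohomology is Alexander--Spanier cohomology over $\Q$, and $H^*_T$ is Borel cohomology. The letter $C$ denotes constants which may change from line to line.

\section{Variational structure of periodic solutions}

For a loop $z=\sum_k e^{2\pi ktJ}z_k\in H^{1/2}(S^1,\C^N)$ put
$$a(z)=\pi\sum_k k|z_k|^2,\qquad \|z\|^2=\sum_k|k||z_k|^2,\qquad
{\cal A}_H(z)=a(z)-\int_0^1H(z)\,dt .$$
Let $H$ be smooth with $|D^2H|\le K$, where $K$ is a positive integer. Denote by $E$ the span of the modes with $|k|\le K$. For $v\in E$, the function ${\cal A}_H(v+w^++w^-)$ is uniformly convex in the modes $w^+$ with $k>K$, and uniformly concave in the modes $w^-$ with $k<-K$. So it has a unique critical point $w(v)=w^+(v)+w^-(v)$, and we set
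\begin{equation}\label{red}
f_H(v)={\cal A}_H(v+w(v))=\min_{w^+}\max_{w^-}{\cal A}_H(v+w^++w^-).
\end{equation}

{\bf Proposition 2.1.} (Saddle point reduction, cf. \cite{AmZ}, \cite{CoZ}) {\it

(i) The maps $f_H:E\to\R$ and $w:E\to H^1(S^1,\C^N)$ are smooth, also in parameters on which $H$ depends smoothly. For such a parameter $\eta$ we have $\partial_\eta f_H(v)=-\int_0^1\partial_\eta H(v+w(v))\,dt$.

(ii) The map $v\mapsto v+w(v)$ identifies the critical points of $f_H$ with the $1$-periodic solutions of $\dot z=X_H(z)$. Its derivative identifies the kernel of the Hessian with the $1$-periodic solutions of the linearized equation.

(iii) The construction commutes with time shifts and with unitary maps preserving $H$.

(iv) We have $|f_H-f_{H'}|\le\sup|H-H'|$ and
${\cal A}_H(v+w^+(v))\le f_H(v)\le{\cal A}_H(v+w^-(v))$.

(v) If $\nabla H(0)=0$, then $\|w(v)\|^2\le K\|v\|_{L^2}^2$.}

\medskip
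Here (iv) follows from (\ref{red}). For (v), put $z=v+w(v)$. Then $2\pi k w_k=(\nabla H(z))_k$ for $|k|>K$, so $4\pi^2\sum k^2|w_k|^2\le K^2\|z\|^2_{L^2}$. This gives first $\|z\|_{L^2}\le2\|v\|_{L^2}$, and then (v).

We also need the equivariant Conley index.

\medskip
{\bf Proposition 2.2.} (cf. \cite{Flo}, \cite{Bar}, \cite{Cha}) {\it Let a torus $T$ act orthogonally on a Euclidean space, and consider the negative gradient flow of a smooth invariant function $f$.

(i) A compact isolating neighbourhood remains isolating under $C^1$-small changes of $f$, and its Conley index is unchanged.

(ii) A compact $T$-invariant isolating neighbourhood contains a compact $T$-invariant index pair $(N,L)$. The $H^*(BT)$-module $H_T^*(N,L)$ depends only on the isolated invariant set. The intersection of $(N,L)$ with the fixed space of a subgroup is an index pair for the restricted flow.

(iii) Put $N^b=L\cup(N\cap\{f\le b\})$. Let $b<b'$ be levels containing no critical point in $N$. Suppose that the critical points in $N$ between these levels form finitely many $T$-orbits with a common value. Then $H^*_T(N^{b'},N^b)$ is the direct sum of the equivariant critical modules of these orbits.}

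\medskip
{\bf Lemma 2.3.} {\it Let $f(v,\eta)$ be smooth on an open subset of $\R^D\times\R$, and let $Z=\{\partial_vf=0\}$. The image of $Z$ under $(\eta,\partial_\eta f)$ has measure zero in $\R^2$.}

\medskip
{\bf Proof.} Let $Z_d$ consist of those points of $Z$ for which $d$ is the least dimension of a submanifold containing a neighbourhood of the point in $Z$. Cover $Z_d$ by countably many open subsets $O$ of $Z$, each contained in a $d$-dimensional submanifold $S$. By minimality of $d$, the restriction of every $\partial f/\partial v_i$ to $S$ has zero differential at the points of $O\cap Z_d$. Since $d(df)=0$, the form $d(\partial_\eta f)\wedge d\eta$ vanishes on $TS$ at these points. They are therefore critical for $(\eta,\partial_\eta f)|_S$, and Sard's theorem applies. \hb

\section{A normal form at a minimum}

Let $G\ge0$ be smooth near $0\in\C^m$, with $G(0)=0$. By Taylor's formula,
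\begin{equation}\label{gla}
|\nabla G|^2\le CG\qquad\mbox{near }0.
\end{equation}
The matrix $JD^2G(0)$ acts on $\C^m/\ker D^2G(0)$ as a skew-symmetric map for the inner product induced by $D^2G(0)$. Hence, after a linear symplectic change of coordinates, $\C^m=V_1\oplus V_2$ with $V_1=\C^{m_1}$ and $V_2=\C^{m-m_1}$, and the quadratic part of $G$ is
\begin{equation}\label{quad}
\sum_{j=1}^{m_1}\pi\kappa_j|z'_j|^2+Q_2(z''),\qquad (z',z'')\in V_1\oplus V_2,
\end{equation}
where $\kappa_j>0$ and $(JD^2Q_2)^2=0$. We call the $\kappa_j$ the {\it frequencies} of $G$.

The smallest rational subspace containing $(\kappa_j)$ contains a vector $(b_j)$ of positive integers. For integers $k_j$ we then have
\begin{equation}\label{res}
\sum k_j\kappa_j=0\quad\Longrightarrow\quad\sum k_jb_j=0.
\end{equation}
In Sections 3 and 4, the circle acts on $V_1$ with weights $b_j$, and trivially on $V_2$.

The next lemma is related to normal forms along slow manifolds, cf. \cite{GeL}. Its point is that the error is bounded by a power of $G$ rather than of $|z|$, so it is useful even when $G$ is flat in some directions.

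\medskip
{\bf Lemma 3.1.} {\it For every integer $d\ge2$ there are symplectic coordinates centred at $0$, in which the quadratic part of $G$ still has the form (\ref{quad}), and a smooth circle invariant function $\tilde G$, such that $|G-\tilde G|\le CG^d$ near $0$.}

\medskip
{\bf Proof.} We work in the ring of smooth germs at $0$. Let $I$ be the ideal generated by the partial derivatives of $G$. By (\ref{gla}) it suffices to make $G$ invariant modulo $I^{2d}$.

{\bf Step 1.} {\it Invariance modulo $I^3$.}

Put $L(z)=JD^2G(z)$. Let $\Pi(z)$ be the spectral projection of $L(z)$ belonging to the eigenvalues away from $0$. Its image and kernel are $\omega$-orthogonal. Put $W(z)=\varphi(L(z))$, where $\varphi=\pm\sqrt{-1}\,b_j$ near $\pm2\pi\sqrt{-1}\,\kappa_j$, and $\varphi=0$ near $0$. This is well defined by (\ref{res}). The matrix $W(z)$ generates a linear symplectic circle action which commutes with $L(z)$, and so preserves $D^2G(z)$.

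A linear map $A$ which nearly preserves the symplectic forms can be corrected to the symplectic map $A(A^\dagger A)^{-1/2}$, where $\dagger$ is the symplectic adjoint. Apply this to the average over $\vartheta$ of $e^{\vartheta W(z)}\Pi(z)e^{-\vartheta W(0)}|_{V_1}$. We get a smooth family of equivariant symplectic isomorphisms $\iota(z):V_1\to{\rm im}\,\Pi(z)$.

Let $S=\{z:\Pi(z)X_G(z)=0\}$. This is the zero set of the submersion $\Pi(0)\Pi(z)X_G(z)\in V_1$. So $S$ is a symplectic submanifold tangent to $V_2$ at $0$, and its ideal is contained in $I$. Let $I_S$ be the restriction of $I$ to $S$. For a vector field $v$ tangent to $S$, differentiation gives $L\Pi v=-(\partial_v\Pi)X_G$. Hence $\Pi v\equiv0$ modulo $I_S$. Project $\iota$ to $(TS)^\omega$ along $TS$, and correct it as above. We obtain a symplectic frame $\iota':V_1\to(TS)^\omega$ with $\iota'\equiv\iota$ modulo $I_S$.

By the Darboux--Weinstein theorem there are symplectic coordinates $(z',z'')$ with $S=\{z'=0\}$ and $\partial/\partial z'=\iota'$ along $S$. In particular the components of $z'$ lie in $I$. Expand $G$ in $z'$. On $S$ we have $dG\circ\iota=-\omega(X_G,\iota\,\cdot)=0$, so the coefficients $dG\circ\iota'$ of the linear term lie in $I_S^2$. Modulo $I_S$, the quadratic term is the invariant form $Q_{z''}(z')=\frac12D^2G(\iota z',\iota z')$. Thus
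\begin{equation}\label{nf3}
G\equiv g(z'')+Q_{z''}(z')\pmod{I^3},\qquad g=G|_S .
\end{equation}
By Nakayama's lemma, $I$ is generated by the components of $y=(z',\nabla g)$. For the same reason, every function congruent to $G$ modulo $I^3$ has Jacobian ideal $I$.

{\bf Step 2.} {\it Induction.}

Suppose that $G$ satisfies (\ref{nf3}) and is invariant modulo $I^j$, where $j\ge3$. Modulo $I^{j+1}$, it is then the sum of an invariant function and a function $P(z'',y)$, where $P$ is a homogeneous polynomial of degree $j$ in $y$ with zero average over the circle.

By (\ref{nf3}), $X_Gy\equiv\Lambda(z'')y$ modulo $I^2$, where
$$\Lambda(z'')=JD^2Q_{z''}\oplus D^2g(z'')J .$$
This matrix commutes with the circle action, and its second block is nilpotent at $z''=0$. Consider the derivation induced by $\Lambda(0)$ on polynomials of degree $j$ with zero average. Its eigenvalues have the form $2\pi\sqrt{-1}\sum k_i\kappa_i$ with $\sum k_ib_i\ne0$. By (\ref{res}) it is invertible, and the same holds for $\Lambda(z'')$ with $z''$ small. Since $X_Gz''\in I$, there is therefore $\zeta=\zeta(z'',y)\in I^j$ with $X_G\zeta\equiv P$ modulo $I^{j+1}$.

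Let $\psi_s$ be the flow of $X_\zeta$. We have $X_\zeta\in I^{j-1}$ and $X_\zeta\circ\psi_s=D\psi_s\,X_\zeta$. Hence $\psi_s-{\rm id}\in I^{j-1}$, with coefficients smooth in $s$. Taylor's formula gives $X_\zeta\circ\psi_s-X_\zeta\in I^{2j-3}\subset I^j$, so $\psi_1-{\rm id}\equiv X_\zeta$ modulo $I^j$. Therefore
$$G\circ\psi_1\equiv G+X_\zeta G=G-X_G\zeta\equiv G-P\pmod{I^{j+1}}.$$
This function satisfies (\ref{nf3}) and is invariant modulo $I^{j+1}$. \hb

\section{Periodic solutions near a degenerate minimum}

{\bf Theorem 4.1.} {\it Let $G\ge0$ be smooth near $0\in\C^m$, with $G(0)=0$. Suppose that, in some neighbourhood of $0$, the only solution of $\dot z=X_G(z)$ having a positive rational period is $z\equiv0$. Then $D^2G(0)$ is positive definite, and all its frequencies are irrational.}

\medskip
The proof uses a Lagrange multiplier as in \cite{Rab}, and the linking sets of H. Hofer and E. Zehnder (\cite{HoZ}, Chapter 3).

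\medskip
{\bf Proof.} By hypothesis $0$ is an isolated critical point, so it is a strict minimum. Assume that $V_2\neq0$. Apply Lemma 3.1 with $d=13$. Fix a ball $B$ about $0$, of radius less than $1$, such that on a neighbourhood of $\bar B$ the hypothesis and the lemma hold and $\tilde G\ge G/2$.

Choose a smooth function $\chi$ with $0\le\chi'\le1$, $\chi(s)=s$ for $s\le2$, and $\chi(s)=3$ for $s\ge4$. For small $c>0$ put $G_c=c\chi(G/c)$ on $B$, and $G_c=3c$ outside $B$. Define $\tilde G_c$ in the same way. By (\ref{gla}) for $G$ and $\tilde G$, the Hessians of $G_c$ and $\tilde G_c$ are bounded independently of $c$. Moreover $|G_c-\tilde G_c|\le Cc^{13}$. All constants $C$ in this proof are independent of $c$. Put
$$\tau=20/c,\qquad\delta=c^{11}.$$
Let $q(z)=q_0(|z|^2)$, where $q_0$ is smooth and convex, vanishes on $[0,1]$, and equals $\frac{3\pi}2(s-2)$ for $s\ge3$. Let $\beta:\R\to[-2,\tau+2]$ be smooth, with $0\le\beta'\le1$ and $\beta(\eta)=\eta$ on $[-1,\tau+1]$. Finally put
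$$k_0(\eta)=\min\{\eta-20,\;c\eta-20,\;\tau-\eta\}.$$
Then $k_0\le0$ and $k_0(\tau)=0$. For a smooth function $k$ with $|k-k_0|\le\delta$, define on ${\cal E}=E\times\R$
$$\Phi(v,\eta)=f_{\beta(\eta)G_c+q}(v)+k(\eta),\qquad
\tilde\Phi(v,\eta)=f_{\beta(\eta)\tilde G_c+q}(v)+k(\eta).$$
Here we take $K=[C_0c^{-2}]$, with $C_0$ a large constant. The function $\tilde\Phi$ is invariant under the circle action of Section 3. For small $c$,
\begin{equation}\label{close}
|\Phi-\tilde\Phi|\le\delta,\qquad D:=\dim{\cal E}\le Cc^{-2}.
\end{equation}

{\bf Step 1.} {\it There are arbitrarily small $c$, and corresponding functions $k$, such that
\begin{equation}\label{van}
H^*({\cal E},\{\Phi<b\})=0\qquad\mbox{for all }b\ge3\delta.
\end{equation}}

Let ${\cal P}_c$ be the set of positive periods of solutions of $\dot z=X_G(z)$ in $B\cap\{G=c\}$. It is a closed subset of $\R$. Apply Lemma 2.3 to $f_{\eta G_{c_0}}(v)$, for a fixed $c_0$ and for $\eta$ in bounded intervals. By Proposition 2.1 and Fubini's theorem, ${\cal P}_c$ has measure zero for almost every small $c$. Fix such a $c$.

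Cover $({\cal P}_c\cap[0,\tau])\cup\{0,\tau\}$ by finitely many open intervals which meet this set, have rational endpoints and disjoint closures, and have total length less than $\delta/4$. Let $k_1$ be the continuous piecewise linear function which equals $k_0$ near $-\infty$ and has the following slopes:
\begin{itemize}
\item $1$ on the first interval and to its left;
\item $-1$ on all other intervals and to the right of the last one;
\item $c$ between the intervals.
\end{itemize}
Then $|k_1-k_0|\le\delta/2$. The corners $\eta_1<\dots<\eta_l$ of $k_1$ are positive rational numbers, and $\eta_1<\delta$. We obtain $k$ by smoothing $k_1$ in the $\varepsilon$-neighbourhoods of the corners, with $k'$ monotone in each of them.

A critical point of $\Phi$ corresponds to a $1$-periodic solution $z$ for $\beta(\eta)G_c+q$ with
$$k'(\eta)=\beta'(\eta)G_c(z)\in[0,3c].$$
Away from the corners this forces $G(z)=c$ and $\eta\in{\cal P}_c\cap[0,\tau]$, with $\eta$ between the intervals. This is impossible.

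Near $\eta_1$, the Hessian of $\eta G_c$ is small, so the solutions in $B$ are constant. The other non-constant solutions are circles on which $q_0'=\pi$, and their action is at most $3\pi$. So the critical values near $\eta_1$ are at most $3\pi+k(\eta)<0$.

Near $\eta_i$ with $i\ge2$, we have $z\subset B\cap\{G\le c\}$. As $\varepsilon\to0$, such solutions subconverge in $C^1$ to $1$-periodic solutions for $\eta_iG$, and these vanish by hypothesis. So for small $\varepsilon$ the critical values there are at most $k(\eta)+\delta\le2\delta$.

Finally, $\nabla_v\Phi$ differs from the invertible linear map $v\mapsto-J\dot v-3\pi v$ by a bounded term, and $|\partial_\eta\Phi|\ge1-3c$ for large $|\eta|$. Thus $|\nabla\Phi|$ is bounded below outside a compact set. The gradient flow now gives (\ref{van}).

\medskip
The fixed set of the circle in ${\cal E}$ is ${\cal E}_2=E_2\times\R$, where $E_2$ consists of the loops in $E$ with values in $V_2$. Let $\Psi=\tilde\Phi|_{{\cal E}_2}$. By Proposition 2.1 (iii), $\Psi$ is obtained by the same construction from the restrictions of the Hamiltonians to $V_2$.

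\medskip
{\bf Step 2.} {\it For $2\delta\le b\le c^8/2$, the restriction map
$$H^*({\cal E}_2,\{\Psi<b\})\to H^*({\cal E}_2,\{\Psi<2\delta\})$$
is non-zero.}

Write $E_2=E_2^+\oplus E_2^{\le0}$ according to the sign of the Fourier index. Since $(JD^2Q_2)^2=0$, the kernel of $Q_2$ is coisotropic. So in suitable linear Darboux coordinates $Q_2$ depends only on the momenta. Rescaling momenta and positions inversely, we find $\Theta\in{\rm Sp}(V_2)$ with
$$|\Theta|\le Cc^{-1/2},\qquad\tau Q_2(\Theta u)\le|u|^2 .$$
The Hamiltonian $\hat H=(\tau\tilde G_c+q)\circ\Theta$ on $V_2$ then satisfies
$$|D^2\hat H|\le K,\qquad\hat H(u)\le|u|^2+Cc^{-5/2}|u|^3 ,$$
provided $C_0$ is large. The map $\Theta$ preserves $a$, the space $E_2$, and the span of the modes with $|k|>K$. By uniqueness of $w(v)$, we get $\Psi(\Theta v,\tau)=f_{\hat H}(v)+k(\tau)$.

Let $v\in E_2^+$ with $\|v\|=c^4$, and put $u=v+w^+(v)$, where $w$ is formed with $\hat H$. By Proposition 2.1 (v), $c^4\le\|u\|\le Cc^3$. By Proposition 2.1 (iv) and the embedding $H^{1/2}\subset L^3$,
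$$f_{\hat H}(v)\ge(\pi-1)\|u\|^2-Cc^{-5/2}\|u\|^3\ge c^8 .$$
Therefore
\begin{equation}\label{gam}
\Psi\ge c^8-\delta\quad\mbox{on}\quad\Gamma=\{(\Theta v,\tau):v\in E_2^+,\ \|v\|=c^4\}.
\end{equation}

Next let $e_1(t)=e^{2\pi tJ}z_0$, where $z_0\in V_2$ is a unit vector. For large $\varrho$ put
$$\Omega=\{(v_0+se_1,\eta):\ v_0\in E_2^{\le0},\ \|v_0\|_{L^2}\le\varrho,\ 0\le s\le\varrho,\ |\eta|\le\varrho\}.$$
For $v=v_0+se_1$ and $z=v+w^-(v)$, we have $a(z)\le\pi s^2$. Since $q(z)\ge\max\{0,\frac{3\pi}2|z|^2-3\pi\}$, it follows that
$$a(z)-\int_0^1 q(z)\,dt\le3\pi-\frac\pi2\|v\|_{L^2}^2,$$
and that the left side is non-positive when $s=0$. Also
$$-\beta(\eta)\int_0^1\tilde G_c(z)\,dt+k(\eta)\le3c\max\{-\eta,0\}+k_0(\eta)+\delta .$$
The right side is at most $\delta$, and it tends to $-\infty$ as $|\eta|\to\infty$. By Proposition 2.1 (iv), $\Psi\le\delta$ on $\partial\Omega$ when $\varrho$ is large.

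The form $a$ is positive definite on $\Theta E_2^+$ and non-positive on $E_2^{\le0}$. Hence $E_2=\Theta E_2^+\oplus E_2^{\le0}$. Let $p$ be the projection to the first summand, and consider the map
$$(v,\eta)\mapsto(\|\Theta^{-1}pv\|-c^4,\ v-pv,\ \eta-\tau)\in{\cal V}:=\R\times E_2^{\le0}\times\R .$$
Its zero set is $\Gamma$. On $\Omega$ it is the restriction of an affine isomorphism, whose zero is interior to $\Omega$ for large $\varrho$. By (\ref{gam}), it pulls the generator of $H^*({\cal V},{\cal V}\setminus\{0\})$ back to a class in $H^*({\cal E}_2,\{\Psi<b\})$. This class is non-zero on $(\Omega,\partial\Omega)$, which proves Step 2.

\medskip
{\bf Step 3.} {\it We have $V_2=0$.}

Denote the pair $({\cal E},\{\tilde\Phi<b\})$ by ${\cal Z}_b$. By (\ref{close}),
$$\{\tilde\Phi<b\}\subset\{\Phi<b+\delta\}\subset\{\tilde\Phi<b+2\delta\}.$$
So by (\ref{van}), the map $H^*({\cal Z}_{b+2\delta})\to H^*({\cal Z}_b)$ vanishes for $b\ge2\delta$.

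The Borel spectral sequence of ${\cal Z}_b$ has $E_2^{i,j}=H^i(BS^1)\otimes H^j({\cal Z}_b)$, and this is zero unless $0\le j\le D$. The map $H^*_{S^1}({\cal Z}_{b+2\delta})\to H^*_{S^1}({\cal Z}_b)$ is zero on the $E_2$-terms, so it raises the filtration by at least one. A composition of $D+1$ such maps is therefore zero. Thus
$$H^*_{S^1}({\cal Z}_b)\to H^*_{S^1}({\cal Z}_{2\delta})\quad\mbox{vanishes for}\quad b=2\delta(D+2)\le Cc^9 .$$
By the localization theorem (\cite{AlP}, Chapter 3), after inverting the generator $u$ of $H^*(BS^1)$, this map is the map of Step 2 tensored with $\Q[u,u^{-1}]$. For small $c$ we have $Cc^9<c^8/2$, a contradiction. Hence $D^2G(0)$ is positive definite.

\medskip
{\bf Step 4.} {\it The frequencies are irrational.}

Suppose that $\eta_0=1/\kappa_j$ is rational. For all rational $\eta$ near $\eta_0$, including $\eta_0$, the only critical point of $f_{\eta G_c}$ in a fixed small ball is $0$. By Proposition 2.2 (i), its Conley index is the same for all these $\eta$. The quadratic part of $f_{\eta G_c}$ at $0$ is $\pi\sum_{k,i}(k-\eta\kappa_i)|z_{k,i}|^2$. It is non-degenerate for $\eta\ne\eta_0$ near $\eta_0$, and its Morse index is different on the two sides of $\eta_0$. This is a contradiction. \hb

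\section{Proof of the main theorems}

From now on $(Y,\alpha)$ has a circle symmetry, and we assume:

\medskip
{\bf (F)} {\it The set of closed Reeb orbits is finite.}

\medskip
The fields $R$ and $X$ commute, both preserve $\mu$, and $\iota_Xd\alpha=-d\mu$. So $\mu\not\equiv0$, and $d\mu$ vanishes exactly where $X=\mu R$. In particular, a critical point with non-zero value lies on a closed Reeb orbit. By (F), every closed orbit $y$ is $\rho$-invariant. Hence $X=\mu_yR$ along $y$, where $\mu_y$ is the value of $\mu$ on $y$. On the symplectization $(Y\times(0,\infty),d(r\alpha))$, the functions $r$ and $r\mu$ generate $R$ and $X$.

\medskip
{\bf Proof of Theorem 1.4.} Let $\mu$ have a local extremum along the closed orbit $x$, with $\mu_x\ne0$. The action is locally free near $x\times\{1\}$ in the symplectization, and it lifts to a free action on a finite cover of a tubular neighbourhood. By the equivariant Darboux theorem, this cover has symplectic coordinates $(\vartheta,{\cal I},z)\in S^1\times\R\times\C^{n-1}$ in which $X=\partial_\vartheta$ and ${\cal I}=r\mu$, with $z=0$ along $x$.

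Since $d{\cal I}=\mu_x\,dr$ along $x$, the hypersurface $\{r=1\}$ is a graph ${\cal I}=\mu_x-G(z)$. Thus $G=\mu_x-\mu$ on $Y$. Up to parametrization, the Reeb orbits near $x$ are the solutions of
$$\dot\vartheta=1,\qquad\dot z=X_G(z).$$
A solution $z\not\equiv0$ with a rational period gives a closed Reeb orbit other than $x$. By (F), a small neighbourhood of $x$ contains no such orbit. So Theorem 4.1 applies to $G$ or to $-G$. It shows that $x$ is a non-degenerate critical circle of $\mu$, with irrational frequencies $\kappa_1,\dots,\kappa_{n-1}$. A non-zero power of the linearized return map of $x$ has the eigenvalues $e^{\pm2\pi\sqrt{-1}\kappa_j}$, so $x$ is irrationally elliptic.

For the last assertion, note that $\mu$ has a non-zero global extremum. By what we have proved, $\mu$ is not constant, so its maximum and minimum are attained on different orbits. \hb

\medskip
Reversing the action if necessary, we assume that $M=\max\mu>0$. Fix a closed orbit $x$ with $\mu_x=M$, and let $\kappa_1,\dots,\kappa_{n-1}>0$ be its frequencies, as above.

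\medskip
{\bf Proposition 5.1.} {\it Assume {\rm (P)} and {\rm (F)}. Let $\theta_0>0$, and put $e=\#\{j:\theta_0\kappa_j\in\Z\}$. Then $\mu$ takes at least $e$ different values on the closed orbits $y$ which satisfy}
\begin{equation}\label{comm}
\mu_y<M,\qquad\theta_0(M-\mu_y)\in A_y\Q .
\end{equation}

Let ${\cal L}_1\subset\xi\oplus U$ be the subbundle in (P). The action lifts to the orientation cover of ${\cal L}_1$. Passing to this cover preserves (F), the frequencies, the values $\mu_y$, and the sets $A_y\Q$. So in proving the proposition we may assume that ${\cal L}_1$ is orientable. Put ${\cal W}=Y\times(\frac12,\frac32)$.

\medskip
{\bf Lemma 5.2.} {\it There is an equivariant exact symplectic embedding of $({\cal W},r\alpha)$ into a unitary representation $\C^N$, whose symplectic normal bundle has an orientable invariant Lagrangian subbundle ${\cal L}$.}

\medskip
{\bf Proof.} We begin as in \cite{GoT}. By the Mostow--Palais theorem, ${\cal W}$ embeds equivariantly in an orthogonal representation $V$. Extending $r\alpha$ by zero on the normal spaces gives an equivariant embedding ${\cal W}\to T^*V=V\otimes\C$, which pulls the Liouville form back to $r\alpha$.

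Let $\nu$ be its symplectic normal bundle. With invariant compatible complex structures,
$$\xi\oplus\C\oplus\nu\cong V\otimes\C,\qquad\xi\oplus U\cong{\cal L}_1\otimes\C .$$
Choose a real $S^1$-bundle ${\cal L}_2$ such that ${\cal L}_1\oplus{\cal L}_2$ is the product bundle with fibre a representation $V'$. Then ${\cal L}_2$ is orientable, and
$$\nu\oplus\C\oplus\bar U\oplus(V'\otimes\C)\cong(V\oplus U_{\R}\oplus{\cal L}_2)\otimes\C .$$
It remains to add $\C\oplus\bar U\oplus(V'\otimes\C)$ to the ambient representation. \hb

\medskip
For $\theta$ near $\theta_0$, consider on ${\cal W}$ the Hamiltonian
$$F_\theta=\theta_0Mr+\tfrac12(r-1)^2-\theta r\mu .$$
Its vector field is
\begin{equation}\label{vf}
sR-\theta X,\qquad s=\theta_0M+r-1 .
\end{equation}
A $1$-periodic solution at radius $r$ has action
\begin{equation}\label{act}
r(s-\theta\mu)-F_\theta=\tfrac12(r^2-1).
\end{equation}

Identify a tubular neighbourhood of ${\cal W}$ in $\C^N$ equivariantly with a neighbourhood of the zero section in the symplectic normal bundle ${\cal L}\oplus{\cal L}^*$. Write normal vectors as ${\bf n}=({\bf n}_+,{\bf n}_-)$. On this neighbourhood let
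$$H_\theta=F_\theta\circ{\rm pr}+\lambda\,\langle{\bf n}_+,{\bf n}_-\rangle .$$
The field of the first term is tangent to ${\cal W}$, and agrees there with (\ref{vf}). With the appropriate sign of the pairing, the field of the second term has normal linearization $\lambda({\bf n}_+,-{\bf n}_-)$. So over $Y\times[\frac34,\frac54]$,
$$X_{H_\theta}(|{\bf n}_+|^2-|{\bf n}_-|^2)\ge(2\lambda-C)|{\bf n}|^2-C\lambda|{\bf n}|^3 .$$
Fix $\lambda$ large, and then a thin invariant tube ${\cal T}$ over $Y\times(\frac34,\frac54)$. Every periodic solution in ${\cal T}$ lies in ${\cal W}$. The quadratic part of the same inequality shows that every periodic solution of the linearized equation along it is tangent to ${\cal W}$.

Cut $H_\theta$ off outside ${\cal T}$, to get compactly supported invariant functions on $\C^N$. Put $f_\theta=f_{H_\theta}:E\to\R$. This function is invariant under the torus $T=S^1\times S^1$, which acts by
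$$((\sigma,\vartheta)z)(t)=\rho_\vartheta z(t+\sigma).$$
The fixed space $E_0$ of the first factor consists of the constant loops.

Let ${\cal C}$ be the compact set of critical points of $f_{\theta_0}$ given by solutions in $Y\times\{1\}$. By (\ref{vf}), ${\cal C}\cap E_0=\{\mu=M\}\times\{1\}$, a finite union of circles. Choose a compact invariant neighbourhood ${\cal U}$ of ${\cal C}$, so small that the following hold. First, the loops $v+w(v)$ lie in ${\cal T}$ for $v\in{\cal U}$ and $\theta$ near $\theta_0$. Second, ${\cal U}\cap E_0$ lies in disjoint neighbourhoods of these circles.

By (\ref{act}), the critical points of $f_{\theta_0}$ in ${\cal U}$ with value $0$ are those of ${\cal C}$. It follows that ${\cal U}\cap\{|f_{\theta_0}|\le\varepsilon\}$ is an isolating neighbourhood whenever $\pm\varepsilon$ are small regular values. Indeed, otherwise complete trajectories in these sets would meet $\partial{\cal U}$, and letting $\varepsilon\to0$ would give a critical point on $\partial{\cal U}$ with value $0$. Fix a small such $\varepsilon$, and a $T$-invariant index pair $(N,L)$ in this neighbourhood.

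Choose an invariant cut-off function $\zeta$, supported in the interior of $N\setminus L$ and equal to $1$ near the critical points of $f_{\theta_0}$ in $N$. Replace $f_\theta$ by $f_{\theta_0}+\zeta(f_\theta-f_{\theta_0})$. For $\theta$ close to $\theta_0$, this changes neither the critical points in $N$ nor the function near them. The flow near $L\cup\partial N$ is now independent of $\theta$. So $(N,L)$ is an index pair for all $\theta$ close to $\theta_0$.

Now let $\theta$ be {\it rational} and close to $\theta_0$. Along a $1$-periodic solution of (\ref{vf}), the time-$s$ map of $R$ agrees with $\rho_\theta$, which has finite order. For a critical point in $N$ we have $s>0$, so the solution lies over a closed Reeb orbit $y$, and $s-\theta\mu_y\in A_y\Z$. By (F) and (\ref{act}), when $\varepsilon$ and $|\theta-\theta_0|$ are small this is equivalent to
\begin{equation}\label{crit}
\theta_0(M-\mu_y)\in A_y\Z,\qquad r=1+(\theta-\theta_0)\mu_y .
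\end{equation}
Let ${\cal Y}$ be the set of closed orbits satisfying the first condition. Then the critical set of $f_\theta$ in $N$ consists of one circle $y_\theta$ for each $y\in{\cal Y}$. By (\ref{act}) and (\ref{crit}), the critical value is a strictly increasing function of $\mu_y$ if $\theta>\theta_0$, and a strictly decreasing one if $\theta<\theta_0$.

The element $(\sigma,\vartheta)\in T$ moves a loop of $y_\theta$ by the Reeb flow for the time $\sigma\theta_0(M-\mu_y)+\vartheta\mu_y$. So $y_\theta$ is a $T$-orbit. The identity component of its stabilizer is the circle $S_b$, $b=\mu_y$, with Lie algebra spanned by
\begin{equation}\label{stab}
(b,\,-\theta_0(M-b)).
\end{equation}
Since $M>0$, different values of $b$ give different circles. Let $\ell_b\in H^2(BT)$ generate the kernel of $H^*(BT)\to H^*(BS_b)$. The classes $\ell_b$ are pairwise non-proportional.

\medskip
{\bf Lemma 5.3.} {\it Let $\theta\ne\theta_0$ be rational and close to $\theta_0$. Let $y\in{\cal Y}$ and $b=\mu_y$. On the equivariant critical module of $y_\theta$, multiplication by $\ell_b$ is zero, and multiplication by $\ell_{b'}$ is injective for $b'\neq b$.}

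\medskip
{\bf Proof.} We first show that $S_b$ acts trivially on the kernel of the Hessian. Fix $p\in y$. The linearized time-one map of (\ref{vf}) sends $\partial_r$ to $\partial_r+R$, fixes $R$, and preserves $\xi_p$. Let $P_\theta$ be its restriction to $\xi_p$. The kernel of the Hessian is then $\R R\oplus\ker(P_\theta-1)$.

The field $bR-X$ vanishes along $y$ and preserves $\alpha$. Let $\Lambda$ be its linearization on $\xi_p$. By (\ref{vf}) and (\ref{crit}),
$$P_\theta=P_{\theta_0}\,e^{(\theta-\theta_0)\Lambda},$$
and $P_{\theta_0}$ commutes with $\Lambda$. Considering joint eigenvalues, we see that for small $\theta-\theta_0\ne0$ the space $\ker(P_\theta-1)$ lies in the generalized kernel of $\Lambda$. On the other hand, the generator (\ref{stab}) acts on the initial values of solutions at radius $r$ by the field
$$b(sR-\theta X)-\theta_0(M-b)X=s(bR-X).$$
So it annihilates $R$, and it acts on $\ker(P_\theta-1)$ by the nilpotent map $s\Lambda$. A nilpotent generator of a circle action is zero, which proves our assertion.

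Take a slice at a point of $y_\theta$, and let $\Gamma_y$ be the stabilizer. By the equivariant splitting lemma, $f_\theta$ on the slice is locally $S_b$-equivalent to the sum of its restriction to the $S_b$-fixed subspace and a non-degenerate invariant quadratic form on the complement. By the Thom isomorphism, the $S_b$-equivariant critical module on the slice is free over $H^*(BS_b)=H^*(BT)/(\ell_b)$. The $T$-equivariant critical module of $y_\theta$ is its submodule of invariants under the finite group $\Gamma_y/S_b$. The lemma follows. \hb

\medskip
{\bf Proof of Proposition 5.1.} Fix rational numbers $\theta_-<\theta_0<\theta_+$ close to $\theta_0$. Let $b_1,\dots,b_l$ be the values of $\mu$ on ${\cal Y}$ other than $M$. It suffices to prove $l\ge e$. Put
$${\cal M}=H_T^*(N,L),\qquad\ell=\ell_{b_1}\cdots\ell_{b_l}.$$
Let $(N_x,L_x)$ be the part of $(N\cap E_0,L\cap E_0)$ near $x$. It is an index pair for $x_\theta$ in $E_0$, for both $\theta=\theta_\pm$. Denote the restriction map by
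$$\Upsilon:{\cal M}\to{\cal B}:=H_T^*(N_x,L_x).$$
This map does not depend on $\theta$, and we shall study its image using $\theta_-$ and $\theta_+$ in turn. Note that $S_M$ is the circle of time shifts. We write $H^*(BS_M)=\Q[u]$.

\medskip
{\bf Claim 1.} {\it The module ${\cal B}$ is free of rank one over $\Q[u]$. The restriction map from the critical module of $x_{\theta_\pm}$ to ${\cal B}$ has image $u^{d_\pm}{\cal B}$, where $d_+-d_-=e$.}

At a point of $x_\theta$, the decomposition
$$T\C^N=\xi\oplus{\rm span}(R,\partial_r)\oplus({\cal L}\oplus{\cal L}^*)$$
is orthogonal for $\omega$ and for $D^2H_\theta$. On $\xi$ the Hessian is positive definite by Theorem 1.4, with frequencies $\theta\kappa_j$. On the second summand it is $dr^2$, and on the third it is hyperbolic.

Near $x_\theta$ we have $f_\theta|_{E_0}=-H_\theta$. So $x_\theta$ is a non-degenerate critical circle in $E_0$, with negative bundle isomorphic to $\xi\oplus\R\oplus{\cal L}$. This bundle is orientable, and the Thom isomorphism gives the first assertion.

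On the non-constant modes, the second and third summands contribute non-degenerate quadratic forms, whose indices are constant for $\theta$ near $\theta_0$. In suitable coordinates the first contributes $\pi\sum(k-\theta\kappa_j)|z_{k,j}|^2$, summed over $j$ and $0<|k|\le K$. Hence $x_{\theta_\pm}$ is a non-degenerate critical circle in $E$, and its indices $2d_\pm$ on the non-constant modes differ by $2e$. Time shifts fix no non-zero vector among these modes. So the corresponding Euler class is a non-zero multiple of $u^{d_\pm}$, and Claim 1 follows.

\medskip
For $\theta=\theta_\pm$, filter $(N,L)$ by the values of $f_\theta$ as in Proposition 2.2 (iii). The level corresponding to $b\in\{b_1,\dots,b_l,M\}$ contributes a module $C_b^\pm$ with the properties of Lemma 5.3.

\medskip
{\bf Claim 2.} {\it All connecting homomorphisms of these two filtrations vanish.}

Suppose inductively that the cohomology below the level of $b$ is an iterated extension of modules $C^\pm_{b'}$ with $b'\neq b$. It is then annihilated by the product of the corresponding classes $\ell_{b'}$. This product acts injectively on $C_b^\pm$. So the connecting homomorphism into $C_b^\pm$ is zero, and the induction continues.

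\medskip
For $\theta_-$, the level of $M$ is the lowest. By Claim 2, the restriction ${\cal M}\to C_M^-$ is onto. The higher levels contain no critical point in $E_0$, so $\Upsilon$ is the composition of this map with the restriction $C_M^-\to{\cal B}$. The summands of $C_M^-$ belonging to maxima other than $x$ restrict to zero. By Claim 1,
\begin{equation}\label{minus}
\Upsilon({\cal M})=u^{d_-}{\cal B}.
\end{equation}

For $\theta_+$, the level of $M$ is the highest. So $C_M^+$ is a submodule of ${\cal M}$, and the quotient is annihilated by $\ell$. Thus $\ell{\cal M}\subset C_M^+$, and Claim 1 gives
\begin{equation}\label{plus}
\ell\,\Upsilon({\cal M})\subset\Upsilon(C_M^+)=u^{d_+}{\cal B}.
\end{equation}
On ${\cal B}$, the class $\ell$ acts as a non-zero multiple of $u^l$. By (\ref{minus}) and (\ref{plus}), $u^{l+d_-}{\cal B}\subset u^{d_+}{\cal B}$. Therefore $l\ge d_+-d_-=e$. \hb

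\medskip
{\bf Proof of Theorem 1.2.} We may assume (F). Partition $\{1,\dots,n-1\}$ into classes, where $i$ and $j$ belong to the same class if $\kappa_i/\kappa_j\in\Q$. For a class ${\cal K}$, choose $\theta_0>0$ with $\theta_0\kappa_j\in\Z$ for all $j\in{\cal K}$. Proposition 5.1 gives at least $\#{\cal K}$ closed orbits $y$ with
$$0<\frac{M-\mu_y}{A_y}\in\Q\,\kappa_j\qquad(j\in{\cal K}).$$
No orbit satisfies this condition for two different classes, and $x$ satisfies it for none. Together with $x$, we obtain at least $1+\sum_{\cal K}\#{\cal K}=n$ closed orbits. \hb

\medskip
{\bf Proof of Corollary 1.3.} We may assume that $n\ge2$ and, after a linear symplectic change of coordinates, that the circle lies in ${\rm U}(n)$. Its fixed subspace has codimension at least two, so it acts non-trivially on $\Sigma$. Take a primitive of $\omega|_\Sigma$ which does not vanish on the characteristic line field, and average it over the circle. The result is an invariant contact form, whose closed Reeb orbits are the closed characteristics. We have $\xi\oplus\C\cong\Sigma\times\C^n$ equivariantly. Hence (P) holds with $U=\C\oplus\overline{\C^n}$, the Lagrangian subbundle being the diagonal. Now apply Theorem 1.2. \hb

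\end{document}
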